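\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\defn}[1]{\emph{\textbf{#1}}}
\newcommand{\tilo}{\widetilde{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}

\title{Listing Even Cycles as Fast as Detecting Them}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $k\ge2$, and let $G$ be an undirected graph with $n$ vertices, $m$ edges and $t$ cycles of length $2k$. One such cycle can be found in time $O(\min(m^{2k/(k+1)},n^2))$. It has been open whether all of them can be listed in about the same time plus $t$. For $6$-cycles the best bound in terms of $m$ was $\tilo(m^{1.6}+t)$, due to Vassilevska Williams and Westover [ITCS 2025]. Nakos, Ngo and Panayi [2026] extended it to $\tilo(m^{(2k^2-k+1)/(k^2+1)}+t)$ for all $k$.

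We give a deterministic algorithm that lists all $2k$-cycles in time $\tilo(\min(m^{2k/(k+1)},n^2)+t)$, for every fixed $k$. In particular, $6$-cycles can be listed in time $\tilo(m^{1.5}+t)$. The algorithm also yields enumeration with polylogarithmic delay. The bound in terms of $m$ was known to follow from the Unbalanced Supersaturation Conjecture. We show that this conjecture is false, and use a supersaturation lemma for colliding paths in its place.
\end{abstract}

\section{Introduction}

We study the problem of listing the copies of $C_{2k}$, the cycle of length $2k$, in an undirected graph $G$. Throughout, $k\ge2$ is a constant, and $G$ has $n$ vertices, $m$ edges and $t$ copies of $C_{2k}$. The algorithm is not told $t$.

Even cycles are special because every graph with at least $100kn^{1+1/k}$ edges contains a $C_{2k}$~\cite{BS}. Yuster and Zwick~\cite{YZ} showed how to detect a $C_{2k}$ in time $O(n^2)$. Dahlgaard, Knudsen and St\"ockel~\cite{DKS} achieved time $O(m^{2k/(k+1)})$ by counting \emph{capped} walks, which are walks whose first vertex is the largest in an ordering by degree. Since listing includes detection, the natural targets for listing are $\tilo(n^2+t)$ and $\tilo(m^{2k/(k+1)}+t)$.

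Both targets are met for $k=2$~\cite{JX,AKLS}. Jin, Vassilevska Williams and Zhou~\cite{JVZ} met the first one for $k=3$. They asked for an extension to larger $k$, and for an enumeration algorithm with polylogarithmic delay. In terms of $m$, the long-standing bound was $\tilo(m^{2-1/k}+t)$~\cite{AYZ}. Vassilevska Williams and Westover~\cite{VW} improved it to $\tilo(m^{1.6}+t)$ for $k=3$. Nakos, Ngo and Panayi~\cite{NNP} then obtained $\tilo(m^{(2k^2-k+1)/(k^2+1)}+t)$ for all $k$. The second target remained open for every $k\ge3$ (see also~\cite{KRV}).

Both~\cite{VW} and~\cite{NNP} prove weak forms of the \defn{Unbalanced Supersaturation Conjecture} of Jin and Zhou, stated in~\cite{VW}. It asserts that a bipartite graph with parts $A,B$ and
\[ m\ge100k\bigl(|A|+|B|+(|A||B|)^{(k+1)/(2k)}\bigr) \]
edges has $t\ge\Omega(m^{2k}/(|A||B|)^k)$. The conjecture would imply both targets.

\subsection{Our contributions}

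We meet both targets for every $k$, with no hypothesis.

\begin{theorem}\label{thm:main}
For every fixed $k\ge2$ there is a deterministic algorithm that lists all $C_{2k}$'s in time $\tilo(\min(m^{2k/(k+1)},n^2)+t)$.
\end{theorem}

For $k=3,4,5$, the exponent of $m$ drops from $8/5$, $29/17$, $23/13$ to $3/2$, $8/5$, $5/3$. The bound $\tilo(n^2+t)$ is new for $k\ge4$. We also answer the second question of~\cite{JVZ}.

\begin{corollary}\label{cor:enum}
For every fixed $k\ge2$, the $C_{2k}$'s can be enumerated deterministically with polylogarithmic delay after $\tilo(\min(m^{2k/(k+1)},n^2))$ preprocessing time.
\end{corollary}

The route proposed in earlier work cannot give these results.

\begin{proposition}\label{prop:false}
The Unbalanced Supersaturation Conjecture is false for $k=3$, even if $100k$ is replaced by any other constant. Moreover, there are graphs of maximum degree at most $\sqrt m$ with $O(m^{1.5})$ copies of $C_6$ and $\Omega(m^{1.55})$ capped $3$-walks.
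\end{proposition}

The counterexample has many walks with the same endpoints, but few of them close up into cycles of the right length. Our algorithm therefore stores only one path for each pair of endpoints. When it finds a second path, it records a rule that replaces one by the other. It finds the cycles to which no rule applies, and recovers the rest by running the rules backwards. The cost of the discarded paths is charged to $t$. This already gives $\tilo(n^2+t)$.

For the sparse bound we must also choose where to cut the cycle into two halves. We split the graph into nearly regular layered pieces, and show that each piece has a cut for which both halves are cheap to compute. The cut need not pass through the layer of highest degree. Its existence reduces to the infeasibility of certain linear inequalities between exponents, which we prove by hand for all $k$.

Several of our ingredients have precedents. Organizing the graph into layers and analyzing exponents by linear programs follows~\cite{VW}, and splitting an instance into uniform pieces is central to~\cite{Marx}. The paths we generate are analogous to the locally shortest paths of Demetrescu and Italiano~\cite{DI} and to the admissible paths of Conlon, Janzer and Lee~\cite{CJL}. Running rules backwards is a form of reverse search~\cite{AF}. Closing a zigzag path through a search tree goes back to~\cite{BS,YZ}.

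\subsection{Open Questions}

We have not optimized the logarithmic factors, whose exponent grows with $k$. Can they be removed, giving constant delay as in~\cite{JX} for $k=2$?

We prove no lower bound. A polynomial improvement to the first term of Theorem~\ref{thm:main} would improve the detection algorithms of~\cite{YZ,DKS}. The matching lower bound of~\cite{JX} for $k=2$ assumes the 3SUM Hypothesis, which has recently been refuted~\cite{AV}, so it is natural to ask whether such an improvement exists.

\subsection{Paper Outline}

Section~\ref{sec:organize} splits the graph into regular pieces. Section~\ref{sec:supersat} proves the supersaturation lemmas. Section~\ref{sec:algorithm} gives the algorithm and the $\tilo(n^2+t)$ bound. Section~\ref{sec:cut} proves that a good cut exists, which completes Theorem~\ref{thm:main}. The appendices prove Corollary~\ref{cor:enum} and Proposition~\ref{prop:false}.

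\subsection{Notations}

Implicit constants may depend on $k$, and $\tilo$ hides a factor $(\log m)^{O(1)}$. We assume that $G$ has no isolated vertices. We write $t(v)$ for the number of $C_{2k}$'s through $v$, so $\sum_v t(v)=2kt$. The symbols $m$, $t$ and $t(v)$ always refer to the whole graph $G$.

The elements of $\Z_{2k}$ are \defn{positions}, and $i$ is adjacent to $i\pm1$. A \defn{window} is a sequence $[i,j]=(i,i+1,\dots,j)$ of positions whose \defn{length} $j-i$ is between $1$ and $k$. A window of length $1$ is a \defn{link}. If $z\notin I$ is adjacent to an end of the window $I$, then $I+z$ denotes $I$ extended by $z$. The windows $[i,i+k]$ and $[i+k,i+2k]$ are \defn{opposite}.

A \defn{layered subgraph} of $G$ consists of disjoint vertex sets $V_i$, $i\in\Z_{2k}$, and, for each link $e=\{i,j\}$, a set $E_e$ of edges of $G$ between $V_i$ and $V_j$. An \defn{$I$-path} is a path in it with one vertex in $V_i$ for each $i\in I$. A \defn{layered cycle} is a cycle in it with one vertex in each layer. We write $R_I$ for the set of pairs of vertices that are the ends of an $I$-path.

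A layered subgraph is \defn{$L$-regular} if its layers are nonempty and, for all adjacent $i,j$, the degrees of the vertices of $V_i$ into $V_j$ are positive and within a factor $L$ of each other.

\section{Organizing the Graph}\label{sec:organize}

\begin{lemma}\label{lem:regular}
In time $\tilo(m)$ we can find $\tilo(1)$ layered subgraphs, each $L$-regular for some $L=\tilo(1)$, such that every $C_{2k}$ of $G$ is a layered cycle in at least one of them.
\end{lemma}

\begin{proof}
Color coding~\cite{color} gives, in time $\tilo(n)$, a family of $O(\log n)$ maps $V(G)\to\Z_{2k}$ such that every set of $2k$ vertices is mapped injectively by one of them. Composing these with all permutations of $\Z_{2k}$, we get $O(\log n)$ layered subgraphs that together contain every $C_{2k}$ as a layered cycle. Fix one of them.

Give both orientations of each edge a \emph{label}, initially the least power of two $D_0\ge m$. A \emph{type} assigns a power of two $D_{ij}\in[1,D_0]$ to each of the $4k$ ordered pairs of adjacent positions. There are $\tilo(1)$ types. We perform $4k\log_2D_0+1$ rounds. In each round we do the following separately for each type.
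\begin{enumerate}
\item Take all the layers, and those edges $uv$, with $u\in V_i$ and $v\in V_j$, for which $(u,v)$ has label $D_{ij}$ and $(v,u)$ has label $D_{ji}$.
\item While some $u\in V_i$ has fewer than $D_{ij}/2$ remaining neighbors in an adjacent layer $V_j$, mark $(u,v)$ for each such neighbor $v$, and delete $u$.
\item Output what remains, if it is nonempty.
\end{enumerate}
At the end of the round we halve each marked label once and clear the marks. A label is marked only if it exceeds $2$, so all labels stay in $[1,D_0]$.

Consider a vertex $u$, an adjacent layer, and a value $D<D_0$. Each combination of a round and a type causes fewer than $D$ edges from $u$ into that layer to receive the label $D$. So at most $\tilo(D)$ such edges ever have label $D$, and this also holds for $D=D_0$. Thus all degrees from $V_i$ into $V_j$ in an output lie between $D_{ij}/2$ and $\tilo(D_{ij})$.

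Finally, fix a layered cycle. In each round its $4k$ labels form a type. If the cycle is not in the output for that type, then the first of its vertices to be deleted marks one of these labels. This can happen in at most $4k\log_2D_0$ rounds.
\end{proof}

\section{Supersaturation from Colliding Paths}\label{sec:supersat}

A \defn{branch} of a rooted tree is the subtree rooted at a child of the root. Our only source of cycles is the following lemma.

\begin{lemma}\label{lem:zigzag}
Let $S\subseteq G$ be a tree rooted at $v$ whose leaves all have depth $\ell$, where $1\le\ell\le k-1$. Let $H\subseteq G$ be a bipartite graph between some leaves of $S$ and a set $Z$ disjoint from $S$. Let $F,K\ge2k$. Suppose that every leaf in $H$ has degree at least $F$ in $H$, and that every $z\in Z$ has at least $K$ neighbors in $H$ outside any given branch. Then, with $p=k-\ell$,
\[ t(v)\ge\Omega\bigl(|E(H)|\,K^pF^{p-1}\bigr). \]
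\end{lemma}

\begin{proof}
We build a path $a_0z_1a_1\dots z_pa_p$ in $H$, starting with any edge $a_0z_1$ where $z_1\in Z$. There are at least $K/2$ choices for each later $a_i$ among unused leaves outside the branch of $a_0$. There are at least $F/2$ choices for each later $z_i$ among unused vertices. The tree paths from $v$ to $a_0$ and to $a_p$ meet only at $v$, so they close our path into a cycle of length $2p+2\ell=2k$. Each cycle through $v$ arises at most twice.
\end{proof}

Next, suppose that we extend a family of paths by one edge and the number of pairs of endpoints grows much less than the degree suggests. Then many paths collide, and we can find a vertex at which they split into different branches. The last edge is allowed to go backwards, which is where we use that $G$ is undirected.

\begin{lemma}\label{lem:collide}
Let $1\le\ell\le k-1$. In a subgraph of $G$, let $U_0,\dots,U_\ell$ be disjoint vertex sets, and let $Z$ be either disjoint from all of them or equal to $U_{\ell-1}$. Suppose that each vertex of $U_i$ has at most $B_i$ neighbors in $U_{i-1}$, and that each vertex of $U_\ell$ has at least $F$ neighbors in $Z$.

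Let $R\subseteq U_0\times U_\ell$ be the set of pairs joined by a path through $U_0,\dots,U_\ell$ in this order. Let $R'$ be the set of pairs $(x,z)\in U_0\times Z$ such that $z$ has a neighbor $a$ with $(x,a)\in R$. If $F|R|\ge K|R'|$ and $F,K\ge100k^2$, then for some $0\le j\le\ell-1$,
\[ t\ge\Omega\left(\frac{|R|\,(FK)^{k-\ell+j}}{B_1\cdots B_j}\right). \]
\end{lemma}

\begin{proof}
For each $x\in U_0$ fix a tree $S_x$ rooted at $x$, with its depth-$i$ vertices in $U_i$, whose leaves are the vertices $a$ with $(x,a)\in R$. A \emph{triple} is $(x,a,z)$ where $(x,a)\in R$ and $z\in Z$ is adjacent to $a$. There are at least $F|R|$ triples.

If $Z=U_{\ell-1}$, color $U_{\ell-1}$ red and blue at random, and keep a triple only if $z$ is blue and the parent of $a$ in $S_x$ is red. Some coloring keeps at least $(F-1)|R|/4$ triples. Prune each $S_x$ to the ancestors of the leaves in its triples. In either case we now have at least $F|R|/8$ triples, and no triple $(x,a,z)$ has $z\in S_x$.

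To each node $v$ of $S_x$ we attach a bipartite graph $H_{x,v}$ between the leaves below $v$ and $Z$. Initially $H_{x,x}$ has an edge $az$ for each triple $(x,a,z)$, and the other graphs are empty. We process the nodes of depth less than $\ell$ from the top down. At $v$ we apply the following operations to non-isolated vertices of $H_{x,v}$ for as long as possible.
\begin{itemize}
\item If a leaf has degree less than $F/(50k)$, discard its edges.
\item If $z\in Z$ has fewer than $K/(50k)$ edges to leaves outside the subtree of some child $v'$ of $v$, discard these edges and move the other edges of $z$ to $H_{x,v'}$.
\end{itemize}
At each depth, each pair in $R$ or $R'$ occurs at no more than one node and triggers at most one operation. At most $|R'|$ edges reach depth $\ell$. So the number of edges that stay at smaller depths is at least
\[ \frac{F|R|}{8}-\ell\,\frac{F|R|+K|R'|}{50k}-|R'|\ \ge\ \frac{F|R|}{16}. \]
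Hence $\Omega(F|R|)$ edges stay at some depth $j\le\ell-1$.

Put $p=k-\ell+j$. For $v$ at depth $j$ of $S_x$, Lemma~\ref{lem:zigzag} applies to the subtree below $v$ and the non-isolated part of $H_{x,v}$. It gives $t(v)\ge\Omega(|E(H_{x,v})|K^pF^{p-1})$. Each $v\in U_j$ lies in at most $B_1\cdots B_j$ of the trees $S_x$. Summing over $v\in U_j$ proves the lemma.
\end{proof}

\section{The Listing Algorithm}\label{sec:algorithm}

Fix a layered subgraph and a threshold $T\ge m$. The \defn{easy} windows form the smallest family such that
\begin{itemize}
\item every link is easy, and every subwindow of an easy window is easy;
\item if $I$ is easy and $I+z$ is a window with $|R_{I+z}|\le T$, then $I+z$ is easy.
\end{itemize}
The other windows are \defn{hard}. The goal of this section is the following lemma.

\begin{lemma}\label{lem:list}
There is an algorithm that, given a layered subgraph and $T\ge m$, runs in time $\tilo(T+t)$ and either lists all layered cycles or reports failure. It does not fail if $T\ge t$ and two opposite windows are easy.
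\end{lemma}

Fix an ordering of $V(G)$. We compare two $I$-paths, or two layered cycles, at the first of the positions $0,1,\dots,2k-1$ where they differ. A \defn{rule} $P\to P'$ is a pair of $I$-paths with the same ends and with $P'<P$. Applying it to a layered cycle that contains $P$ gives a smaller layered cycle. The algorithm maintains a growing set of rules. A layered cycle is \defn{reduced} if no rule applies to it.

A \defn{cover} of a window $I$ is a set $\mc P$ of $I$-paths with two properties:
\begin{enumerate}
\item it contains the restriction to $I$ of every reduced cycle;
\item two members that agree at two positions agree at all positions between them.
\end{enumerate}
The second property implies $|\mc P|\le|R_I|$. A cover stays a cover when rules are added. Restricting a cover to a subwindow gives a cover of that subwindow, and $E_e$ is a cover of the link $e$.

\begin{lemma}\label{lem:extend}
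Given a cover $\mc P$ of $I$, we can add rules and compute a cover of a window $I+z$ in time $\tilo(m+|\mc P|+|R_{I+z}|+t)$. Each path is the left side of at most one of the added rules.
\end{lemma}

\begin{proof}
By symmetry let $I=[a,b]$ and $z=b+1$. For $a\le i\le b$ let $\mc P_i$ be the set of restrictions of members of $\mc P$ to positions $i,\dots,b$. Let $\mc Q_b$ be the set of edges from $\mc P_b$ to $V_{b+1}$. For $i=b-1,\dots,a$ do the following.
\begin{itemize}
\item Let $\mc C_i$ be the set of $[i,b+1]$-paths whose restriction to $[i,b]$ is in $\mc P_i$ and whose restriction to $[i+1,b+1]$ is in $\mc Q_{i+1}$.
\item For each pair of ends that occurs in $\mc C_i$, put the smallest path $P'\in\mc C_i$ with these ends into $\mc Q_i$. Add the rule $P\to P'$ for every other $P\in\mc C_i$ with these ends.
\end{itemize}
By downward induction, the restriction of a reduced cycle to $[i,b+1]$ lies in $\mc C_i$, and hence in $\mc Q_i$. Two members of $\mc Q_a$ that agree at positions $i<j$ agree in between: if $j\le b$ because $\mc P$ is a cover, and if $j=b+1$ because $\mc Q_i$ has one path for each pair of ends. So $\mc Q_a$ is a cover.

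Each $\mc C_i$ is a join of two stored sets, so the running time is $\tilo(m+|\mc P|+\sum_i|\mc C_i|)$. We claim that
\begin{equation}\label{eq:candidates}
|\mc C_i|\le O(|\mc P|+|\mc Q_i|+t).
\end{equation}
Fix $v\in V_i$. The members of $\mc P_i$ that start at $v$ form a tree of depth $b-i\le k-1$. The members of $\mc C_i$ that start at $v$ correspond bijectively to their last edges, which form a bipartite graph $H_v$ between the leaves and $V_{b+1}$.

The neighbors in $H_v$ of a vertex of $V_{b+1}$ lie in distinct branches. Otherwise $\mc Q_{i+1}$ would contain two paths with the same ends. Repeatedly delete vertices of degree at most $2k$ from $H_v$. By Lemma~\ref{lem:zigzag} with $F=K=2k$, only $O(t(v))$ edges remain. Summed over $v$, the deletions remove at most $2k(|\mc P_i|+|\mc Q_i|)$ edges. This proves~\eqref{eq:candidates}.

Every member of $\mc P_{i+1}$ extends to a member of $\mc P_i$, so $|\mc Q_{i+1}|\le|\mc C_i|$. Also $|\mc Q_a|\le|R_{I+z}|$. Applying~\eqref{eq:candidates} for $i=a,a+1,\dots,b-1$ bounds every $|\mc C_i|$ by $O(|\mc P|+|R_{I+z}|+t)$.
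\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:list}]
Start with no rules and with the covers of the links. For as long as possible, obtain a cover of a new window, either by restriction or by an extension from $I$ to $I+z$ that has not been tried. We abandon an extension, and drop its rules, if it returns more than $T$ paths or exceeds the $\tilo(T)$ time that Lemma~\ref{lem:extend} guarantees when $t,|R_{I+z}|\le T$. There are $O(1)$ attempts. If $T\ge t$, every easy window receives a cover. We report failure unless two opposite windows have covers.

Join these two covers on their ends. This takes time $\tilo(T)$ and gives a set of layered cycles that includes all reduced ones. Now explore backwards from this set. For each cycle found and each rule $P\to P'$ with $P'$ contained in the cycle, replace $P'$ by $P$, and keep the result if it is new. We store the rules in a search tree indexed by their right sides.

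A cycle that is not reduced is turned by some rule into a smaller cycle. So, by induction on the order, every layered cycle is found. Each replacement is determined by the resulting cycle and a rule that applies to it, and $O(1)$ rules apply to any one cycle. Hence the exploration takes time $\tilo(T+t)$.
\end{proof}

When $T\ge n^2$ every window is easy. So trying $T=m,2m,4m,\dots$ on each subgraph from Lemma~\ref{lem:regular} already lists all $C_{2k}$'s in time $\tilo(n^2+t)$.

\section{Finding Two Opposite Easy Windows}\label{sec:cut}

It remains to prove that a smaller threshold suffices.

\begin{theorem}\label{thm:cut}
There is a constant $c=c(k)$ with the following property. If $L\ge2$ is polylogarithmic in $m$, $m$ is large enough, and $T\ge L^c\max(m^{2k/(k+1)},t)$, then every $L$-regular layered subgraph of $G$ has two opposite easy windows.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:cut}]
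On each subgraph from Lemma~\ref{lem:regular}, run the algorithm of Lemma~\ref{lem:list} with $T=m,2m,4m,\dots$ until it succeeds. This happens with $T\le\tilo(\min(m^{2k/(k+1)},n^2)+t)$. Remove duplicates by sorting.
\end{proof}

\subsection{The linear constraints}

Let $\lambda=\max(m^{1/(k+1)},t^{1/(2k)})$, so that $m\le\lambda^{k+1}$ and $t\le\lambda^{2k}$. Define $y_i$, $d_e$, $r_I$ and $\tau$ by
\[ |V_i|=\lambda^{k-y_i},\qquad |E_e|=\lambda^{k+1-d_e},\qquad |R_I|=\lambda^{2k+r_I},\qquad T=\lambda^{2k+\tau}. \]
For a link $e=\{i,j\}$ put
\[ f_{ij}=y_i-d_e,\qquad \phi_e=y_i+y_j-d_e,\qquad \psi_e=f_{ij}+f_{ji}=\phi_e-d_e. \]
The average degree from $V_i$ into $V_j$ is $\lambda^{1+f_{ij}}$. Thus $\phi_e$ measures the density of $E_e$, and $\psi_e$ measures the product of its two average degrees. All of $y,d,f,\phi,\psi$ vanish for a $\lambda$-regular graph with $\lambda^{k+1}$ edges per link.

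Consider the following constraints. In them, $I=(x_0,\dots,x_\ell)$ is any window, read in either direction, with ends $x=x_0$ and $a=x_\ell$, and $z$ is any position adjacent to $a$.
\begin{enumerate}
\item[(A1)] For every link $e=\{i,j\}$ we have $d_e\ge0$, $f_{ij}\ge-1$ and $r_e=1-k-d_e$.
\item[(A2)] $r_I\le-y_x-y_a$.
\item[(A3)] If $\ell\le k-1$ and $z\notin I$, then $r_{I+z}\le r_I+1+f_{az}$.
\item[(A4)] Let $\ell\le k-1$. Let $\mu$ be either $r_I+1+f_{az}+y_x+y_z$ or, if $z\notin I$, the quantity $r_I+1+f_{az}-r_{I+z}$. For each of these choices, if $f_{az}>-1$ and $\mu>0$, then for some $0\le j\le\ell-1$,
\begin{equation}\label{eq:A4}
r_I+(k-\ell)+(k-\ell+j)(f_{az}+\mu)\le\sum_{i=1}^{j}f_{x_ix_{i-1}}.
\end{equation}
\item[(B1)] Links are easy, and every window that contains a hard window is hard.
\item[(B2)] If $I$ is easy and $I+z$ is hard, then $r_{I+z}\ge\tau$.
\item[(B3)] Of any two opposite windows, at least one is hard.
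\end{enumerate}

\begin{proposition}\label{prop:LP}
Suppose that real numbers $y_i,d_e,r_I,\tau$, together with a partition of the windows into easy and hard ones, satisfy \textup{(A1)--(A4)} and \textup{(B1)--(B3)}. Then $\tau\le0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:cut}, assuming Proposition~\ref{prop:LP}]
Suppose that no two opposite windows are easy. Then (A1), (A2) and (B1)--(B3) hold exactly. By regularity, (A3) holds up to an additive error $\eps=O(\log L/\log\lambda)$.

For (A4), apply Lemma~\ref{lem:collide} with $U_i=V_{x_i}$, $Z=V_z$ and
\[ F=\lambda^{1+f_{az}}/L,\qquad K=\lambda^\mu/L,\qquad B_i=L\lambda^{1+f_{x_ix_{i-1}}}. \]
We have $F|R|\ge K|R'|$ for both choices of $\mu$, because $|R'|\le|V_x||V_z|$, and $R'=R_{I+z}$ when $z\notin I$. If $F$ or $K$ is below $100k^2$, then $f_{az}\le-1+\eps$ or $\mu\le\eps$. Otherwise the lemma and $t\le\lambda^{2k}$ give~\eqref{eq:A4} up to an error $\eps$.

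Fix the set of hard windows and one alternative in each instance of (A4), namely $f_{az}\le-1$, or $\mu\le0$, or~\eqref{eq:A4} for a particular $j$. There are $O(1)$ ways to do this. Each gives a system $M\xi\le b$ of linear inequalities in $\xi=(y,d,r,\tau)$ that depends only on $k$ and these choices. Our values satisfy $M\xi\le b+\eps\mathbf 1$ for one such system.

By Proposition~\ref{prop:LP}, $M\xi\le b$ has no solution with $\tau>0$. By Farkas' lemma, a fixed nonnegative combination of its rows gives either $0\le-1$ or $\tau\le b'$ with $b'\le0$. For our values this yields $\eps\ge\Omega(1)$ or $\tau\le O(\eps)$. The first is false for large $m$. The second says that $T\le L^{O(1)}\lambda^{2k}$, which is false for large $c$.
\end{proof}

The rest of the section proves Proposition~\ref{prop:LP}. We assume $\tau>0$ and derive a contradiction. The constraints are invariant under rotations and reflections of $\Z_{2k}$.

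Call a link \defn{fast} if $\psi_e>0$. \defn{Column} $i$ is the pair $\{i,i+k\}$. It is \defn{bad} if $s_i:=y_i+y_{i+k}>0$. Put
\[ \sigma=\tfrac12\max\bigl(0,\max_e\psi_e\bigr),\qquad \Gamma(I)=\tfrac12\sum_{\text{links }e\subseteq I}\psi_e. \]

The plan is as follows. We choose an extremal fast link, and use (A4) to find two hard windows that overlap in a single link on the far side of the cycle. Adding up the bounds for these two windows shows that their common link is fast, and this contradicts the extremal choice. The addition is immediate if no column is bad. Bad columns need a separate charging argument.

\subsection{Hard windows and fast links}

\begin{claim}\label{clm:basic}
The following hold.
\begin{enumerate}
\item[(a)] If $I$ is hard and $a$ is an end of $I$, then $r_{I'}>0$ for some window $I'\subseteq I$ with end $a$.
\item[(b)] $-1\le y_i<1$ for all $i$.
\item[(c)] If $I=[i,j]$ is hard and has length $\ell$, then $\Gamma(I)>k-\ell+\frac12(y_i+y_j)$.
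\item[(d)] If column $i$ is bad and $[i,i+k]$ is hard, then $[i,i+k-1]$ and $[i+1,i+k]$ are hard. Hence so are $[i-1,i+k-1]$ and $[i+1,i+k+1]$.
\end{enumerate}
\end{claim}

\begin{proof}
For (a), apply (B2) to the shortest hard subwindow with end $a$.

For (b), (A1) gives $y_i\ge-1$. By (B3), $i$ is an end of a hard window. So (a) and (A2) give $0<-y_i-y_x\le1-y_i$ for some $x$.

For (c), we use the identity
\begin{equation}\label{eq:identity}
f_{az}=\tfrac12\psi_{\{a,z\}}+\tfrac12(y_a-y_z).
\end{equation}
The quantity $\ell-k+\Gamma(I)-\frac12(y_i+y_j)$ equals $r_I$ when $I$ is a link. It increases by $1+f_{az}\ge0$ when we extend $I$ from an end $a$ to $z$. So, by (A3), it is at least $r_{I'}$ for every $I'\subseteq I$. Now apply (a).

For (d), (A2) gives $r_{[i,i+k]}<0$. Apply (B2) and then (B1).
\end{proof}

By~\eqref{eq:identity} and Claim~\ref{clm:basic}(b), the right side of~\eqref{eq:A4} satisfies
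\begin{equation}\label{eq:stretch}
\sum_{i=1}^{j}f_{x_ix_{i-1}}\le j\sigma+\tfrac12(y_{x_j}-y_x)\le j\sigma+1.
\end{equation}

\begin{claim}\label{clm:short}
Let $I$ have length at most $k-1$, with $r_I>0$. Let $a$ be an end of $I$, and let $e=\{a,z\}$ be a link.
\begin{enumerate}
\item[(a)] If $\phi_e>0$, then $r_I+y_a+\psi_e<\sigma$.
\item[(b)] If $z\notin I$ and $f_{az}>-1$, then $r_{I+z}\ge r_I+1+f_{az}-\max(0,\sigma-f_{az})$.
\end{enumerate}
\end{claim}

\begin{proof}
Whenever (A4) applies to $I$, we have $f_{az}+\mu<\sigma$. Otherwise the left side of~\eqref{eq:A4} would exceed $1+j\sigma$, contrary to~\eqref{eq:stretch}. With the second choice of $\mu$ this gives (b).

For (a), note that $f_{az}=\phi_e-y_z>-1$. The first choice of $\mu$ is $r_I+(1+y_x)+\phi_e\ge r_I+\phi_e>0$. Finally, $f_{az}+\phi_e=y_a+\psi_e$.
\end{proof}

If fast links exist, define
\[ \rho=\max\{y_a+\psi_e: e\text{ is fast and }a\in e\}. \]
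A fast link $e=\{a,z\}$ with $y_a\ge y_z$ has $y_a\ge f_{az}\ge\psi_e/2$. It follows that
\begin{equation}\label{eq:rho}
\rho\ge3\sigma,\qquad\text{and}\qquad \phi_e=y_a+\psi_e-f_{az}\le\rho\ \text{ for every fast link }e.
\end{equation}

\begin{claim}\label{clm:top}
Suppose that fast links exist. Rotate and reflect so that $\rho$ is attained at $a=0$ and $[0,k]$ is hard. Let $I=[0,k-1]$ and $w=r_I+1+y_{k-1}$. Then $I$ and $[k+1,2k]$ are easy, $w>0$, and for some $0\le j\le k-2$,
\begin{equation}\label{eq:top}
r_I+1+(j+1)\rho<\sum_{i=k-1-j}^{k-2}f_{i,i+1}.
\end{equation}
Moreover, $\sigma<1/3$.
\end{claim}

\begin{proof}
Let $e=\{0,z\}$ attain $\rho$. Then $\phi_e>0$ and $y_0+\psi_e\ge\sigma$. By Claim~\ref{clm:short}(a), no window of length at most $k-1$ with end $0$ has positive $r$. So these windows are easy, by Claim~\ref{clm:basic}(a). Now (B2) and (A3) give $0<r_{[0,k]}\le w$.

Apply (A4) to $I$, with $x=k-1$, $a=0$ and the first choice of $\mu$. We have $f_{0z}=\phi_e-y_z>-1$, $\mu=w+\phi_e>0$ and $f_{0z}+\mu=w+\rho>\rho$. This gives~\eqref{eq:top}.

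The left side of~\eqref{eq:top} exceeds $-y_{k-1}+\rho+j\sigma$. By~\eqref{eq:stretch} we get $\rho<\frac12(y_{k-1-j}+y_{k-1})<1$. Hence $\sigma<1/3$ by~\eqref{eq:rho}.
\end{proof}

If there are no fast links then $\sigma=0$. So $\sigma<1/3$ in all cases.

\subsection{Bad columns}

Write $e_j=\{j,j+1\}$, and abbreviate $d_{e_j},\phi_{e_j},\psi_{e_j}$ to $d_j,\phi_j,\psi_j$. Each end of a window lies in one \defn{inner} link, which is contained in the window, and one \defn{outer} link.

Suppose that column $i$ is bad and $[i,i+k]$ is hard. A \defn{group} is a set consisting of the inner link at one end of this window, with or without the outer link at the same end. Its \defn{weight} is the sum of the values $\psi_e$ of its links.

\begin{claim}\label{clm:group}
Every group has weight at most $0$. A group that contains a link with $\phi_e>6\sigma$ has weight less than $-4\sigma$.
\end{claim}

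\begin{proof}
By symmetry, let the window be $[0,k]$ and the end be $0$. The inner link is $e_0$ and the outer link is $e_{-1}$. Put $g=f_{10}$, so that $\phi_0=y_0+g$, and put $\gamma=(1-\sigma)/2$.

We first find a window $I$ with end $0$ and length at most $k-1$ such that
\[ r_I>\max(0,g+\gamma). \]
Both $[0,k-1]$ and $[1,k]$ are hard, by Claim~\ref{clm:basic}(d). If $g\le-\gamma$, apply Claim~\ref{clm:basic}(a) to $[0,k-1]$. If $g>-\gamma$, apply it to $[1,k]$, obtaining $j\le k$ with $r_{[1,j]}>0$. Then Claim~\ref{clm:short}(b) gives
\[ r_{[0,j]}>1+g-(\sigma+\gamma)=g+\gamma>0. \]
Since $r_{[0,k]}\le-s_0<0$, we have $j\le k-1$, and we take $I=[0,j]$.

Now apply Claim~\ref{clm:short}(a) to $I$. For each $h\in\{-1,0\}$ with $\phi_h>0$ it gives
\begin{equation}\label{eq:bad}
y_0+\psi_h<\sigma\qquad\text{and}\qquad \psi_h+\phi_0<\sigma-\gamma=-\frac{1-3\sigma}{2}<0.
\end{equation}
Recall that $\psi_h\le\phi_h$. Considering the two possible signs of $\phi_0$, we get $\psi_0\le0$. Considering the two possible signs of $\phi_{-1}$, we then get $\psi_{-1}+\psi_0\le0$.

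If $\phi_0>6\sigma$, then~\eqref{eq:bad} gives $\psi_0<-6\sigma$. Since $\psi_{-1}\le2\sigma$, both groups have weight less than $-4\sigma$. If $\phi_{-1}>6\sigma$, then
\[ 12\sigma<2\phi_{-1}=\psi_{-1}+y_0+y_{-1}<\sigma+1, \]
so $\sigma<1/11$. By~\eqref{eq:bad}, $\psi_{-1}+\psi_0<-(1-3\sigma)/2<-4\sigma$.
\end{proof}

\subsection{Adding two hard windows}

Call the columns $1,\dots,k-2$ \defn{middle} columns. There are none when $k=2$.

\begin{claim}\label{clm:sum}
Suppose that $[0,k]$ and $[k-1,2k-1]$ are hard. Suppose also that $[j,j+k]$ is hard whenever $j\in\{1,k-2\}$ is a bad middle column. Then $e_{k-1}$ is fast, and every link that is not fast has $\phi_e\le6\sigma$.
\end{claim}

\begin{proof}
For $0\le j\le k-2$, \emph{gap} $j$ is the pair of links $e_j,e_{j+k}$ between columns $j$ and $j+1$. Each of our two windows contains $e_{k-1}$, and together they contain each link of each gap exactly once. Call gap $j$ \emph{plain} if neither $j$ nor $j+1$ is a bad middle column.

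\medskip\noindent\textbf{Plain gaps.}
Let $\beta=s_0/2$ if gap $0$ is plain, and $\beta=0$ otherwise. Let $\beta'=s_{k-1}/2$ if gap $k-2$ is plain, and $\beta'=0$ otherwise. We have
\[ \tfrac12(\psi_j+\psi_{j+k})=\tfrac12(s_j+s_{j+1})-d_j-d_{j+k}. \]
A middle column next to a plain gap has $s_j\le0$. Summing over the links of the plain gaps,
\begin{equation}\label{eq:plain}
\tfrac12\sum_{e\text{ plain}}\psi_e\le\beta+\beta'-\sum_{e\text{ plain}}d_e.
\end{equation}

\medskip\noindent\textbf{The other gaps.}
Let $p,\dots,q$ be a maximal run of bad middle columns. It accounts for gaps $p-1,\dots,q$, and different runs account for different gaps. By (B3) and Claim~\ref{clm:basic}(d), either $[j,j+k]$ is hard for all $j$ in the run, or $[j+k,j+2k]$ is hard for all $j$ in the run. In the first case the links of these gaps split into the groups
\[ \{e_{p-1},e_p\},\qquad \{e_{q+k-1},e_{q+k}\},\qquad \{e_j\}\ \ (p<j\le q),\qquad \{e_{j+k-1}\}\ \ (p\le j<q). \]
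In the second case we add $k$ to all indices. If $p=1$ or $q=k-2$, the first case holds by hypothesis, and we use it.

\medskip\noindent\textbf{The two windows.}
If gap $0$ is plain, then $\Gamma([0,k])>\beta$ by Claim~\ref{clm:basic}(c). Otherwise $[1,k]$ is hard, by Claim~\ref{clm:basic}(d). Then Claim~\ref{clm:basic}(b),(c) and $f_{10}\ge-1$ give
\[ \Gamma([1,k])>1+\tfrac12(y_1+y_k)\ge\tfrac12(1+y_1)\ge\tfrac12d_0\ge0. \]
If $\phi_0>0$, it follows that $\Gamma([0,k])>\frac12(d_0+\psi_0)=\frac12\phi_0>0$. If $\phi_0\le0$, we \emph{discard} $e_0$ from the window and from its group. It is the outer link of that group, so what remains is still a group. In every case, half the sum of $\psi_e$ over the retained links of $[0,k]$ exceeds $\beta$.

Symmetrically, half the sum over the retained links of $[k-1,2k-1]$ exceeds $\beta'$. Here we may discard $e_{2k-2}$, and only if $\phi_{2k-2}\le0$.

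\medskip
Adding these two inequalities and using~\eqref{eq:plain}, we get
\begin{equation}\label{eq:sum}
2\sigma\ \ge\ \psi_{k-1}\ >\ \sum_{e\text{ plain}}d_e+\tfrac12\sum_{\text{groups}}(-\text{weight}).
\end{equation}
Every term on the right is nonnegative, by Claim~\ref{clm:group}. So $e_{k-1}$ is fast.

Suppose that a link $e$ in some gap is not fast and has $\phi_e>6\sigma$. It was not discarded. If it is in a plain gap, it contributes $d_e=\phi_e-\psi_e>6\sigma$ to the right side of~\eqref{eq:sum}. Otherwise its group contributes more than $2\sigma$, by Claim~\ref{clm:group}. Both are impossible.

The only link left is $e_{2k-1}$. The fast link $e_{k-1}$ is an inner link of both our windows. So, by Claim~\ref{clm:group}, neither column $0$ nor column $k-1$ is bad. Therefore
\[ \phi_{2k-1}\le y_{2k-1}+y_0\le-(y_{k-1}+y_k)\le-\psi_{k-1}<0. \qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:LP}]
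We will twice use the following observation.
\begin{quote}
$(*)$ If $[0,k]$ is hard, $[-1,k-1]$ is easy, and either column $1$ is not bad or $[1,k+1]$ is hard, then the hypothesis of Claim~\ref{clm:sum} holds.
\end{quote}
Indeed, $[k-1,2k-1]$ is hard by (B3). If column $k-2$ is bad, then $[-2,k-2]$ is easy by Claim~\ref{clm:basic}(d), so $[k-2,2k-2]$ is hard.

\medskip\noindent\textbf{Bounding the densities.}
We first show that the hypothesis of Claim~\ref{clm:sum} holds after some rotation. This is clear if all windows of length $k$ are hard. Otherwise choose a hard window $[i,i+k]$, with column $i$ bad if there is any bad column. Decrease $i$ for as long as the window stays hard, and rotate so that it ends at $[0,k]$. Then $[-1,k-1]$ is easy. If there is a bad column, then $[1,k+1]$ is hard: either we passed through it, or we did not move and Claim~\ref{clm:basic}(d) applies. So $(*)$ applies.

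By Claim~\ref{clm:sum}, fast links exist, and all other links have $\phi_e\le6\sigma$. With~\eqref{eq:rho} this gives
\begin{equation}\label{eq:dense}
\phi_e\le2\rho\quad\text{for every link }e.
\end{equation}

\medskip\noindent\textbf{The extremal link.}
Now rotate and reflect as in Claim~\ref{clm:top}, and use its notation. By~\eqref{eq:dense},
\[ f_{i,i+1}+f_{i+1,i+2}\le f_{i,i+1}+y_{i+1}=\phi_i\le2\rho. \]
Pair up the $j$ terms on the right side of~\eqref{eq:top}, starting from the first. If $j$ were odd, the unpaired term would be $f_{k-2,k-1}\le2\rho-y_{k-1}$. The sum would then be at most $(j+1)\rho-y_{k-1}$, and~\eqref{eq:top} would give $w<0$. So $j$ is even, the sum is at most $j\rho$, and
\[ r_I+1+\rho<0. \]
This has two consequences. First, $w>0$ gives $y_{k-1}>\rho$. Second, $y_0<\rho$ and (A3) give $r_{[-1,k-1]}\le r_I+1+y_0<0$. As $I$ is easy, (B2) shows that $[-1,k-1]$ is easy.

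If column $1$ is bad, then $[k+1,2k+1]$ is easy by Claim~\ref{clm:basic}(d), because $[k+1,2k]$ is easy. In that case $[1,k+1]$ is hard. So $(*)$ applies again, and Claim~\ref{clm:sum} shows that $e_{k-1}$ is fast. But then $\rho\ge y_{k-1}+\psi_{k-1}>\rho$, a contradiction.
\end{proof}

\appendix

\section{Enumeration with Polylogarithmic Delay}

\begin{proof}[Proof of Corollary~\ref{cor:enum}]
We use a standard search over subgraphs, followed by buffering (compare~\cite{JVZ,JX}). Let $P=\lceil\min(m^{2k/(k+1)},n^2)\rceil$. We first show how to list $\min(N,t)$ distinct cycles in time $\tilo(P+N)$, for any given $N$.

Let $G_i$ consist of the first $i$ edges of $G$. Running Theorem~\ref{thm:main} on $G_i$ with a time limit of $\tilo(P+N)$ either lists all its $C_{2k}$'s or certifies that there are more than $N$. If the run on $G$ finishes, we are done. Otherwise binary search finds an $i$ such that the run finishes on $G_{i-1}$ but not on $G_i$.

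The $C_{2k}$'s of $G_i$ that we have not listed all contain the $i$-th edge $uv$. In each of the $O(\log n)$ layered subgraphs of $G_i$ given by color coding, the layered cycles through $uv$ correspond to the paths between $u$ and $v$ in a directed acyclic graph. After removing dead ends in time $O(m)$, we can generate these with constant delay. Each cycle is generated $O(\log n)$ times, so we reach $N$ distinct cycles in time $\tilo(m+N)$.

Now run this procedure for $N=P,2P,4P,\dots$, stopping when it returns fewer than $N$ cycles. Put each new cycle in a queue. The first run is the preprocessing. If the run for $N$ is not the last, then at least $N$ cycles have entered the queue, and the next run ends within $\tilo(N)$ total time. So we can output one cycle every $\tilo(1)$ steps without emptying the queue before all cycles are known.
\end{proof}

\section{A Counterexample to the Supersaturation Conjecture}

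\begin{proof}[Proof of Proposition~\ref{prop:false}]
For every prime power $q$ there is a generalized quadrangle of order $(q,q^2)$~\cite{PT}. It has $(q+1)(q^3+1)$ points and $(q^2+1)(q^3+1)$ lines. Each line has $q+1$ points, each point is on $q^2+1$ lines, and the incidence graph has girth $8$. Let $A$ be the set of points, let $B$ consist of $r$ copies of each line, and join each point to all copies of the lines through it. As $q\to\infty$,
\[ |A|\sim q^4,\qquad |B|\sim rq^5,\qquad m\sim rq^6. \]

A $C_6$ in this graph consists of three distinct points and three copies of lines. The three underlying lines cannot be distinct, since the girth is $8$. So two of them coincide, and that line contains all three points. The third line shares two points with it, so it is the same line. Therefore $t=O(q^5\cdot q^3\cdot r^3)=O(r^3q^8)$.

For fixed $r$, the ratio of $m$ to $|A|+|B|+(|A||B|)^{2/3}$ tends to $r^{1/3}$. So the hypothesis of the conjecture holds when $r$ is a large enough constant. The conjecture then predicts $t\ge\Omega(m^6/(|A||B|)^3)=\Omega(r^3q^9)$, which is false for large $q$.

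Finally, take $r=\lceil q^{2/3}\rceil$. Then $m=\Theta(q^{20/3})$ and $t=O(q^{10})=O(m^{1.5})$. The points have degree $\Theta(q^{8/3})\le\sqrt m$, which exceeds the degree $q+1$ of the lines. A $3$-walk that starts at a point is therefore capped whenever its first point is larger than its second in the vertex order. The number of such walks is $\Theta(q^4\cdot q^{8/3}\cdot q\cdot q^{8/3})=\Theta(m^{31/20})$.
\end{proof}

\end{document}
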